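\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\Cdy}{Cdy}
\DeclareMathOperator{\CLE}{CLE}
\DeclareMathOperator{\Piv}{Piv}

\begin{document}
\title{Uniform triangulations under the disordered Cardy embedding,\\
and the scaling limit of dynamical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Holden and Sun proved that uniform triangulations converge to
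$\sqrt{8/3}$-Liouville quantum gravity under the Cardy embedding, which is
built from site percolation with parameter $1/2$. We extend their theorem to
i.i.d.\ random parameters $p_v$ of mean $1/2$ and find the exact threshold: on
a triangulation with order $n$ vertices, the embedding is asymptotically
unchanged if and only if $n^{1/4}\E[p_v(1-p_v)]\to\infty$. The main step solves
a problem posed by Holden and Sun: dynamical percolation on uniform
triangulations, with no cutoff, converges in the quenched sense to Liouville
dynamical percolation. We also show that the critical window has width exactly
$n^{-1/4}$.
\end{abstract}

\section{Introduction}

A large uniform planar map, seen as a metric space, is close to a Brownian
surface \cite{LG,Mie}. Miller and Sheffield \cite{MS} identified Brownian
surfaces with $\sqrt{8/3}$-Liouville quantum gravity (LQG) surfaces, and so gave
them a conformal structure. Holden and Sun \cite{HS} showed that percolation
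recovers this structure from the discrete map. They send each vertex of a
triangulation to the point whose barycentric coordinates are the three crossing
probabilities in Smirnov's proof of Cardy's formula \cite{Smi}. Under this
\emph{Cardy embedding}, distances, areas and boundary lengths converge to those
of an LQG disk.

These crossing probabilities average over a fair coin at each of the roughly $n$
vertices. We determine how much of this randomness is needed. For example, one
may freeze the colors of most vertices and average only over a random set of
size much larger than $n^{3/4}$, while a set of size $O(n^{3/4})$ is too small
(Theorem~\ref{thm:main}). We deduce this from the scaling limit of dynamical
percolation on the triangulation (Theorem~\ref{thm:dyn}), which was left open in
\cite{HS}.

\subsection{The Cardy embedding with site disorder}

Let $\Delta=\{(x_1,x_2,x_3)\in(0,1)^3:x_1+x_2+x_3=1\}$. Let $M$ be a
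triangulation of a polygon with three boundary edges $a,b,c$ in counterclockwise
order. They split the boundary vertices into arcs $(a,b)$, $(b,c)$, $(c,a)$.
Color the inner vertices red or blue. The event $E_a(v)$ holds if some simple
path from $(c,a)$ to $(a,b)$, whose intermediate vertices are inner and blue,
passes through $v$ or has $v$ on the same side as $a$. The events $E_b(v)$ and
$E_c(v)$ are obtained by permuting $a,b,c$ cyclically.

\begin{definition}
Given a number $p_v\in[0,1]$ for each inner vertex $v$, let $\P_p$ be the
product measure under which $v$ is red with probability $p_v$. Let
$\Cdy_p(v)\in\ol\Delta$ be the vector
$(\P_p[E_a(v)],\P_p[E_b(v)],\P_p[E_c(v)])$ divided by the sum of its entries, or
the center of $\Delta$ if the sum is zero.
\end{definition}

The embedding of \cite{HS} is the case $p\equiv1/2$.

\subsection{Main result}

Fix integers $\ell^n\sim(3n)^{1/2}$. Let $M^n$ be a \emph{Boltzmann
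triangulation} of the $\ell^n$-gon: self-loops are forbidden, multiple edges are
allowed, and a map with $k$ inner vertices has probability proportional to
$(2/27)^k$. Let $a$ be its root edge and choose $b,c$ uniformly, subject to the
cyclic order. We regard these edges as part of $M^n$. Let $d^n$ be
$(3n/4)^{-1/4}$ times the graph distance. Let $\mu^n$ give mass $(2n)^{-1}$ to
each vertex, and let $\xi^n$ give mass $1/\ell^n$ to each boundary vertex.

For a map $\psi$ from the vertices to $\ol\Delta$, let $d^n_\psi(x,y)$ be the
$d^n$-distance between the vertices whose images are nearest to $x$ and $y$, with
ties broken arbitrarily. Put
$\cX^n(\psi)=(d^n_\psi,\psi_*\mu^n,\psi_*\xi^n)$. We use the uniform topology for
the first entry and the weak topology for the others. Write $\Cdy^n$ for the
embedding of $M^n$ with $p\equiv1/2$, and $\cX^n=\cX^n(\Cdy^n)$. By
\cite[Theorem~1.3]{HS}, $\cX^n$ converges in law to
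$\cX=(d_\Delta,\mu_\Delta,\xi_\Delta)$. This is the metric, area measure and
boundary measure of the unit boundary length $\sqrt{8/3}$-LQG disk $(\Delta,h)$,
with three typical boundary points at the corners.

\begin{theorem}\label{thm:main}
Let $\pi_n$ be a law on $[0,1]$ with mean $1/2$, and let
$\theta_n=4\int x(1-x)\,\pi_n(dx)$. Given $M^n$, let $(p_v)$ be i.i.d.\ with law
$\pi_n$. If $n^{1/4}\theta_n\to\infty$, then $\cX^n(\Cdy_p)\to\cX$ in law.
Moreover, the following are equivalent.
\begin{enumerate}
\item[(i)] $n^{1/4}\theta_n\to\infty$.
\item[(ii)] $\max_v|\Cdy_p(v)-\Cdy^n(v)|\to0$ in probability.
\item[(iii)] For every $k$, the loop ensembles of $k$ conditionally independent
samples of $\P_p$, embedded by $\Cdy^n$, converge jointly with $\cX^n$ to $k$
copies of $\CLE_6$ that are independent of each other and of $h$.
\end{enumerate}
\end{theorem}

Theorems~1.3 and~1.6 of \cite{HS} are the case $\theta_n=1$. The frozen colors
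mentioned above correspond to
$\pi_n=\theta_n\delta_{1/2}+\frac12(1-\theta_n)(\delta_0+\delta_1)$.

\subsection{Quenched scaling limit of dynamical percolation}

Given $M^n$, let $\sigma_0$ be a uniform coloring of the inner vertices, and flip
each color at the rings of an independent Poisson clock of rate $n^{-1/4}$. This
is \emph{dynamical percolation} $(\sigma_t)_{t\ge0}$. We record a coloring
$\sigma$ by its loop ensemble $\Gamma(\sigma)$, or by the set $S(\sigma)$ of
quads with a red crossing, which is an element of the Schramm--Smirnov space
$\cH$. Both are read in a planar drawing of $M^n$ within $o(1)$ of $\Cdy^n$; see
Section~\ref{sec:pre}.

Let $(\omega_t)_{t\ge0}$ be \emph{Liouville dynamical percolation} (LDP)
\cite{GHSS} on $\Delta$, driven by $e^{h/\sqrt6}$, with the time normalization of
\cite[Section~6.3]{HS}. Let $\Gamma_t$ be the loop ensemble determined by
$\omega_t$.

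\begin{theorem}\label{thm:dyn}
Let $\mathbf P^n$ be the conditional law of $(S(\sigma_t))_{t\ge0}$ given $M^n$,
and let $\mathbf P^h$ be that of $(\omega_t)_{t\ge0}$ given $h$, both on the
Skorokhod space of paths in $\cH$. Then
$(\cX^n,\mathbf P^n)\to(\cX,\mathbf P^h)$ in law. For fixed $t_1,\dots,t_k$, the
same holds for the conditional laws of $(\Gamma(\sigma_{t_i}))_{i\le k}$ and
$(\Gamma_{t_i})_{i\le k}$.
\end{theorem}

The same estimates determine how far a constant parameter may move from $1/2$.

\begin{theorem}\label{thm:window}
Let $\tau_n$ be percolation on $M^n$ with constant parameter
$1/2+\lambda_nn^{-1/4}$. Then $S(\tau_n)\to\omega_0$ in law if and only if
$\lambda_n\to0$, and in that case the conditional law given $M^n$ converges in
probability to the same limit. If $\lambda_n\to+\infty$, then every quad is
crossed in the limit. If $\lambda_n\to-\infty$, then no quad is.
\end{theorem}

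\subsection{Outline of the proof}

Holden and Sun study a cutoff dynamics, in which a vertex may flip only if this
changes three loops of area at least $\eps$. They show that it converges to LDP
as $n\to\infty$ and then $\eps\to0$. We take this and their static results as
inputs. What remains is to show that the rejected flips, which are almost all
flips, have no cumulative effect. On the triangular lattice this is the stability
theorem of Garban, Pete and Schramm \cite{GPS18}. Its proof uses arm estimates at
all scales down to the mesh, which we do not have on $M^n$.

We replace it by an inequality for an arbitrary Boolean function
(Lemma~\ref{lem:cube}). To show that a pivotal vertex $v$ still has four long
arms at a later time, we run the dynamics only in a small ball around $v$. Then
$v$ can stop being pivotal only through a second pivotal vertex in that ball. So
it is enough to count close pairs of pivotal vertices at a single time. We can do
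this for boundary-to-boundary crossings of a Boltzmann triangulation. Such
crossings of $M^n$ do not see the bulk, but independent auxiliary percolations
cut out smaller Boltzmann triangulations, and the crossings of these determine
$S(\sigma)$ to any precision.

\subsection{Related works and outlook}

Several embedding problems have been addressed in recent preprints: the Tutte
embedding, circle packing and uniformization of tree-weighted maps
\cite{Hol,HY}, the uniformization of FK maps \cite{OAIa}, and the circle packing
of uniform simple triangulations \cite{HWWM}. Quenched near-critical universality
for Voronoi percolation is treated in \cite{OAIb}. None of these is used here,
and their main theorems do not concern noise or dynamics of percolation on a
random map. To our knowledge, the cutoff theorem of \cite{HS} was the best result
in that direction.

Some ingredients have clear precedents. Noise sensitivity was introduced in
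\cite{BKS}, and its sharp form on the lattice is in \cite{GPS10}. For its link
with partial observation of the colors see \cite{Ahl}, and for its link with
sharp thresholds see \cite{GV}. Our use of pairs of pivotal vertices is related
to the equality of the second moments of the pivotal set and the spectral sample
\cite{GPS10}, and to the differential inequalities of \cite{TV}. Pivotal vertices
are described by ladder times in \cite{BHS}. Obtaining a quenched limit by
averaging in time is an idea of \cite{HS}.

We do not treat other families of maps. We also do not identify the limit in
Theorem~\ref{thm:window} when $\lambda_n\to\lambda\in\mathbb R\setminus\{0\}$; a
candidate is proposed in \cite{GHSS}.

\subsection*{Structure of the paper}

Section~\ref{sec:pre} states the results we quote. Section~\ref{sec:dyn} proves
Theorem~\ref{thm:dyn} assuming a stability statement, and
Section~\ref{sec:cardy} deduces Theorem~\ref{thm:main}. Section~\ref{sec:piv}
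contains the estimates on pivotal vertices. Section~\ref{sec:stab} proves the
stability statement and Theorem~\ref{thm:window}. Two topological lemmas are
proved in the appendix.

\section{Preliminaries}\label{sec:pre}

\subsection{Basic notation}

A \emph{coloring} assigns colors to the inner vertices. Boundary vertices are
blue unless we say otherwise. We write $\sigma^v$ for $\sigma$ with the color of
$v$ flipped, and $\sigma^*$ for $\sigma$ with all inner colors flipped. The
Euclidean disk of center $z$ and radius $s$ is $D(z,s)$.

Let $|M|$ be the surface obtained by making each triangle of $M$ equilateral. The
\emph{cell} of a vertex is its closed star in the barycentric subdivision. It is
a closed disk, since $M$ has no self-loops. The union of the red cells is bounded
by disjoint simple polygons, which we call \emph{loops} and orient with red on
the left. An inner vertex $v$ of $M^n$ is \emph{$\eps$-pivotal} for $\sigma$ if
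at least three loops that belong to exactly one of $\sigma,\sigma^v$ each enclose
$\mu^n$-mass at least $\eps$. This does not depend on the color of $v$. The
\emph{cutoff dynamics} $(\sigma^\eps_t)$ has the same initial state and clocks as
$(\sigma_t)$, but ignores a ring at $v$ unless $v$ is $\eps$-pivotal for its
current state.

\subsection{Loops and quads}

Let $\cL$ be the space of closed sets of oriented loops that contain all constant
loops in $\ol\Delta$. It carries the Hausdorff metric induced by the uniform
distance modulo reparametrization. Below, ``loop'' means a non-constant loop,
parametrized so that it is constant on no interval. We use the following almost
sure properties of a $\CLE_6$ $\Gamma$ on $\Delta$; see \cite{CN,SW} and
\cite[Section~2.4]{HS}.
\begin{itemize}
\item Finitely many loops have diameter above any given positive number. Each
loop has nonzero winding number around some point.
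\item No point is visited more than twice in total. The set of points visited
twice, called \emph{double points}, avoids $\partial\Delta$ and has Hausdorff
dimension $3/4$.
\item A fixed $z\in\ol\Delta$ lies on no loop. If $z\in\Delta$, then arbitrarily
small loops wind around it.
\end{itemize}

We recall the space $\cH$ from \cite{SS}. A \emph{quad} is an embedding of
$[0,1]^2$ into $\Delta$, and quads carry the uniform metric. A \emph{crossing} is
a continuum in the image that joins the left and right sides. We write $Q<Q'$ if
every crossing of $Q'$ contains a crossing of $Q$, and this persists under small
perturbations of both quads. An element of $\cH$ is a closed set $S$ of quads such
that $Q<Q'\in S$ implies $Q\in S$. The space $\cH$ is compact for a metric
$d_\cH$. Each set $\{S:Q\in S\}$ is closed, and it is a neighborhood of every $S$
that contains some $Q'>Q$. By the Schoenflies theorem every quad extends to an
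embedding of a larger square. In these coordinates, shortening a rectangle and
increasing its height gives a smaller quad for $<$.

The loops and crossed quads of critical percolation on the triangular lattice
converge jointly to a pair $(\Gamma,\omega(\Gamma))$ \cite{CN,GPS13}. Each member
of the pair is a measurable function of the other \cite[Theorem~6.10]{HS}.

\subsection{Scaling limit inputs}

The following results are stated in \cite{HS} for decorated metric spaces.
Section~4 of that paper shows that $\Cdy^n$ is asymptotically an isometry that
realizes the convergence, which gives the embedded form below. The limits in
(I2)--(I5) are in law and are joint with that in (I1).
\begin{enumerate}
\item[(I1)] \cite[Theorem~1.3 and Section~4]{HS}. There is a coupling in which,
almost surely, $\cX^n\to\cX$ and
$\max_{u,v}|d^n(u,v)-d_\Delta(\Cdy^n(u),\Cdy^n(v))|\to0$. The embedded boundary
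curve converges uniformly to the parametrization of $\partial\Delta$ by
$\xi_\Delta$, which is a homeomorphism. The sum of the three probabilities
defining $\Cdy^n(v)$ tends to $1$ uniformly in $v$. The metric $d_\Delta$ induces
the Euclidean topology, and $\mu_\Delta$ has full support. Also, $\mu_\Delta$
determines $h$ \cite{BSS}.
\item[(I2)] \cite[Theorem~1.6]{HS}. The embedded loops of $k$ independent uniform
colorings of $M^n$ converge to $k$ copies of $\CLE_6$, independent of each other
and of $h$.
\item[(I3)] \cite{BHS,GHS} and \cite[Proposition~5.1, Lemma~5.28]{HS}. For fixed
$\eps>0$ and a uniform coloring, $n^{-1/4}$ times the counting measure on the
embedded $\eps$-pivotal vertices converges to a finite measure without atoms.
\item[(I4)] \cite{GHS} and \cite[Section~4]{HS}. For a uniform vertex $v$ and a
uniform coloring, $\Cdy^n(v)$, the loops, and the indicators of
$E_a(v),E_b(v),E_c(v)$ converge jointly to $z$, $\Gamma$, and the indicators of
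three events determined by $(z,\Gamma)$. Given $(h,z)$, these events have
probabilities $z_1,z_2,z_3$.
\item[(I5)] \cite[Section~6.3, Lemma~6.5 and the proof of Lemma~3.2]{HS}. For
fixed $\eps>0$, the embedded loops of $(\sigma^\eps_t)$ converge in the Skorokhod
topology to a stationary process $(\Gamma^\eps_t)$ with $\CLE_6$ marginals. It is
piecewise constant, with finitely many jumps in bounded intervals.
\item[(I6)] \cite[Theorem~6.4, Proposition~6.11]{HS} and \cite{GHSS}. As
$\eps\to0$, the process $(\omega(\Gamma^\eps_t))$ converges in law to
$(\omega_t)$ in the Skorokhod topology, jointly with $h$. Given $h$, the process
$(\omega_t)$ is stationary, c\`adl\`ag and Markov, and $\omega_0$ has the law of
$\omega(\Gamma)$. For Borel sets $A,A'\subset\cH$, almost surely
$\P[\omega_0\in A,\ \omega_t\in A'\mid h]\to\P[\omega_0\in A]\,\P[\omega_0\in A']$
as $t\to\infty$.
\end{enumerate}
The process in (I6) is denoted by $\ol\omega_t$ in \cite{HS}. We have moved it
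from the unit disk to $\Delta$ by the conformal map. Its convergence is stated
there for the restrictions to an exhausting family of subdomains, which is
equivalent because $\cH$ is compact and these restrictions separate its points.

We also need some facts on Boltzmann triangulations of the $\ell$-gon. Their
total weight is
\begin{equation}\label{eq:Z}
Z_\ell=\frac{(2\ell-4)!}{(\ell-2)!\,\ell!}\Big(\frac94\Big)^{\ell-1}
\asymp9^\ell\ell^{-5/2},\qquad\ell\ge2,
\end{equation}
where a single edge counts as a triangulation of the $2$-gon. The number $V_\ell$
of inner vertices satisfies $\E V_\ell\asymp\ell^2$, and the variables
$V_\ell/\ell^2$ are uniformly integrable; see \cite{Ang,CLG}. Finally, by
\cite{AHS}, the largest graph diameter of a boundary arc with at most $\eta\ell$
edges, divided by $\ell^{1/2}$, tends to $0$ in probability as $\ell\to\infty$
and then $\eta\to0$.

\subsection{Planar drawings}

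The Cardy embedding need not be injective, so we first perturb it.

\begin{lemma}\label{lem:draw}
There are piecewise linear homeomorphisms $\varphi_n:|M^n|\to\ol\Delta$,
determined by $M^n$, such that $\max_v|\varphi_n(v)-\Cdy^n(v)|$ and the largest
diameter of the image of a face tend to $0$ in probability.
\end{lemma}

We fix any such drawings and identify $|M^n|$ with $\ol\Delta$. This defines
$\Gamma(\sigma)\in\cL$ and $S(\sigma)\in\cH$. The same notation applies to any
\emph{polygonal coloring}, meaning a compact red set bounded by finitely many
disjoint simple polygons.

\begin{lemma}\label{lem:cont}
Almost every $\CLE_6$ $\Gamma$ has the following property. If $\tau_n$ are
polygonal colorings with $\Gamma(\tau_n)\to\Gamma$, then
\begin{enumerate}
\item[(a)] two distinct loops of $\tau_n$ cannot converge to the same loop of
$\Gamma$, even along a subsequence;
\item[(b)] $S(\tau_n)\to\omega(\Gamma)$.
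\end{enumerate}
\end{lemma}

\section{Convergence of dynamical percolation}\label{sec:dyn}

The following proposition is proved in Section~\ref{sec:stab}.

\begin{proposition}\label{prop:stab}
For all $T,\zeta>0$,
\[
\lim_{\eps\to0}\limsup_{n\to\infty}
\P\Big[\sup_{t\le T}d_\cH\big(S(\sigma_t),S(\sigma_t^\eps)\big)>\zeta\Big]=0.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:dyn}]
Every state of $(\Gamma^\eps_t)$ is taken at a rational time, so almost surely
every state has the property in Lemma~\ref{lem:cont}. Finitely many states occur
in a bounded time interval. Hence (I5) gives
$(S(\sigma_t^\eps))\to(\omega(\Gamma^\eps_t))$ in the Skorokhod topology, jointly
with $\cX^n$. By (I6) and Proposition~\ref{prop:stab},
\begin{equation}\label{eq:annealed}
\big(\cX^n,(S(\sigma_t))_{t\ge0}\big)\to\big(\cX,(\omega_t)_{t\ge0}\big)
\quad\text{in law}.
\end{equation}
A stationary c\`adl\`ag process has no fixed discontinuities. For fixed $t$,
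(I2) and Lemma~\ref{lem:cont} give
$(S(\sigma_t),\Gamma(\sigma_t))\to(\omega_t,\Gamma_t)$, and $\Gamma_t$ is a
function of $\omega_t$. So the loops at finitely many times converge jointly with
\eqref{eq:annealed}.

Now let $\Phi$ be a bounded continuous function of the quads and loops at
finitely many times, and let $Y_n=\E[\Phi\mid M^n]$. Let $A^n_k$ be the average
of the shifts of $\Phi$ by the times $1,\dots,k$, and let $A_k$ be its
counterpart for LDP. Stationarity gives $Y_n=\E[A_k^n\mid M^n]$. By the Markov
and mixing properties in (I6), the conditional covariance given $h$ of two
distant shifts tends to zero. Thus $A_k\to\E[\Phi\mid h]=:g(\cX)$ in $L^2$. For
every bounded continuous $g'$, Jensen's inequality gives
\[
\limsup_{n}\E|Y_n-g'(\cX^n)|\le\lim_{k}\E|A_k-g'(\cX)|=\E|g(\cX)-g'(\cX)|.
\]
The right side can be made arbitrarily small. Hence
$(\cX^n,Y_n)\to(\cX,\E[\Phi\mid h])$ in law, jointly for countably many $\Phi$.
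The conditional laws in the theorem are tight as random measures, because their
means converge. A countable determining family of functions $\Phi$ identifies
every subsequential limit.
\end{proof}

\section{Convergence under the disordered Cardy embedding}\label{sec:cardy}

Let $\sigma$ be sampled from $\P_p$. Given only $M^n$, it is a uniform coloring.
Let $v$ be a uniform vertex, conditionally independent of $(p,\sigma)$. Then
$Y^n=(\cX^n,\Cdy^n(v),\Gamma(\sigma))$ converges in law to $Y=(\cX,z,\Gamma)$. We
call a uniformly bounded sequence $g_n=g_n(M^n,v,\sigma)$ \emph{macroscopic} if
$(Y^n,g_n)\to(Y,g(Y))$ in law for a measurable $g$. Bounded continuous functions
of $Y^n$ are macroscopic. By (I4), so are bounded continuous functions of $Y^n$
and the indicators of $E_a(v),E_b(v),E_c(v)$.

\begin{lemma}\label{lem:noise}
Let $g_n$ be macroscopic and put
$D_n=\E[g_n\mid M^n,v,p]-\E[g_n\mid M^n,v]$. If $n^{1/4}\theta_n\to\infty$, then
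$D_n\to0$ in $L^2$. The converse holds unless $g(Y)=\E[g(Y)\mid h,z]$ almost
surely.
\end{lemma}

\begin{proof}
Expanding $g_n$ in the Fourier--Walsh basis for fixed $(M^n,v)$ gives
\[
\rho_n(t):=\E[g_n(\sigma_0)g_n(\sigma_t)]-\E\big[\E[g_n\mid M^n,v]^2\big]
=\E\sum_{A\ne\emptyset}\widehat g_n(A)^2e^{-2t|A|n^{-1/4}}.
\]
So $\rho_n$ is nonincreasing and log-convex. Given $M^n$, two conditionally
independent samples of $\P_p$ form i.i.d.\ pairs of uniform colors that disagree
with probability $\theta_n/2$. They therefore have the law of
$(\sigma_0,\sigma_{t_n})$, where $t_n\in[0,\infty]$ solves
$e^{-2t_nn^{-1/4}}=1-\theta_n$. Hence $\E D_n^2=\rho_n(t_n)$. Note that
$t_n\to\infty$ if and only if $n^{1/4}\theta_n\to\infty$.

For fixed $t$, $\rho_n(t)$ converges to the corresponding quantity $\rho(t)$ for
$g$ and LDP. For continuous functions of $Y^n$ this follows from
Theorem~\ref{thm:dyn} and (I2). The general case follows by approximation, since
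$\E(g_n-g'(Y^n))^2\to\E(g(Y)-g'(Y))^2$ for bounded continuous $g'$.

By mixing, $\rho(t)\to0$ as $t\to\infty$. Monotonicity of $\rho_n$ then gives the
first claim. For the converse, suppose that $\rho(0)>0$ and that $t_n\le t$ along
a subsequence, where $0<t<\infty$. Since LDP is stationary and right-continuous,
$\rho(s)\to\rho(0)$ as $s\to0$. Choose $s\in(0,t)$ with $\rho(s)>0$. By
log-convexity,
$\rho_n(t_n)\ge\rho_n(t)\ge\rho_n(0)(\rho_n(s)/\rho_n(0))^{t/s}$, which has a
positive limit.
\end{proof}

The next lemma lets us pass from a typical vertex to all vertices.

\begin{lemma}\label{lem:arm}
For $z\in\ol\Delta$ and $\zeta>0$, there are $s>0$ and a continuous
$g:\cL\to[0,1]$ with $\E g(\Gamma)<\zeta$, such that the following holds with
probability tending to one. For every coloring $\sigma$ of $M^n$, if
$\1_{E_a(\cdot)}$ is not constant on the vertices in $D(z,s)$, then
$g(\Gamma(\sigma))=1$ or $g(\Gamma(\sigma^*))=1$.
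\end{lemma}

\begin{proof}
There are adjacent vertices $u,w\in D(z,2s)$ such that $E_a(u)$ holds and
$E_a(w)$ fails. Every path $P$ witnessing $E_a(u)$ passes through $u$, since
otherwise it would witness $E_a(w)$. So $u$ has blue arms to $(c,a)$ and $(a,b)$.
It also has a red arm to $(b,c)$. Indeed, otherwise duality in the polygon
between $P$ and $(b,c)$ gives a blue path separating $u$ from $(b,c)$, and
rerouting $P$ along it gives a witness that avoids $u$. These arms may be
trivial, but one side of $\Delta$ is at distance more than $3\kappa$ from $z$,
for an absolute constant $\kappa>0$. So $\sigma$ or $\sigma^*$ has a red path of
inner vertices from $D(z,3s)$ to the complement of $D(z,2\kappa)$.

If $z\in\Delta$, this path rules out any loop in the annulus
$\{3s<|x-z|<\kappa\}$ that winds around $z$. If $z\in\partial\Delta$ and $s$ is
small, the outer loop of its cluster has diameter at least $\kappa$ and meets
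$\ol{D(z,3s)}$. In each case the conclusion defines a closed subset of $\cL$
whose $\CLE_6$ probability tends to $0$ with $s$. For small $s$ we may therefore
take $g$ continuous, equal to $1$ on this set, and of mean less than $\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By (I2), $\E[g(\Gamma(\sigma))\mid M^n]\to\E g(\Gamma)$ in $L^2$ for bounded
continuous $g$. Statement (iii) is equivalent to the same convergence for
$\E[g(\Gamma(\sigma))\mid M^n,p]$: use $k=2$ in one direction and conditional
independence in the other. So Lemma~\ref{lem:noise} shows that (i) and (iii) are
equivalent.

Assume (i) and fix $\zeta>0$. Cover $\ol\Delta$ by finitely many disks from
Lemma~\ref{lem:arm}. On each disk, the oscillation of $\P_p[E_a(\cdot)]$ is at
most $\E[g(\Gamma(\sigma))+g(\Gamma(\sigma^*))\mid M^n,p]$. This is below
$2\zeta$ with probability tending to one, by the previous paragraph applied to
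$p$ and to $1-p$. The same bound holds for $p\equiv1/2$. If we sample a large
fixed number of uniform vertices, then each disk contains one of them with
probability at least $1-\zeta$ for large $n$. At these vertices,
$\P_p[E_a(v)]-\P_{1/2}[E_a(v)]\to0$ in probability by Lemma~\ref{lem:noise}. As
$\zeta$ is arbitrary, this difference tends to zero uniformly in $v$. The same
holds for $E_b$ and $E_c$. The normalizing sums tend to $1$ by (I1), so (ii)
follows.

Assume (ii). Write $z^n=\Cdy^n(v)$ and $y^n=\Cdy_p(v)$, and take
$g_n=z^n_2\1_{E_a(v)}-z^n_1\1_{E_b(v)}$. Then $\E[g_n\mid M^n,v]=0$ and
\[
|\E[g_n\mid M^n,v,p]|\le3\,|z_2^ny^n_1-z^n_1y^n_2|\to0\quad\text{in probability}.
\]
The limit $g(Y)$ has conditional mean zero given $(h,z)$. It is nonzero when
$z\in\Delta$, $z_1\ne z_2$ and the first event in (I4) occurs, which has positive
probability. Lemma~\ref{lem:noise} gives (i).

Finally, under (ii) the push-forwards of $\mu^n$ and $\xi^n$ by $\Cdy_p$ and by
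$\Cdy^n$ have the same limits. In particular, the image of $\Cdy_p$ becomes
dense. If $v_x$ is the vertex whose image under $\Cdy_p$ is nearest to $x$, then
$\Cdy^n(v_x)\to x$ uniformly in $x$. By (I1), $d^n(v_x,v_y)\to d_\Delta(x,y)$
uniformly. Thus $\cX^n(\Cdy_p)\to\cX$.
\end{proof}

\section{Pivotal vertices of crossing events}\label{sec:piv}

Let $U$ be a triangulation of a polygon with four marked boundary edges. They
split the boundary vertices into consecutive nonempty arcs
$\partial_1,\dots,\partial_4$. The \emph{crossing function} $f$ is the indicator
that some path from $\partial_1$ to $\partial_3$ has only inner red intermediate
vertices. By duality, $f=0$ exactly when there is such a blue path from
$\partial_2$ to $\partial_4$. Let
$\Piv=\Piv(\sigma)=\{v:f(\sigma^v)\ne f(\sigma)\}$. Each $v\in\Piv$ has disjoint
arms of alternating colors to the four arcs.

\subsection{A moment bound}

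\begin{lemma}\label{lem:moment}
Let $U$ be a Boltzmann triangulation of the $\ell$-gon, with marked edges at any
fixed positions. Let $\P_x$ be the joint law of $U$ and percolation with constant
parameter $x$. There is an absolute constant $C$ such that
\[
\E_{1/2}|\Piv|^4\le C\ell^2\qquad\text{and}\qquad
\big|\P_x[f=1]-\P_{1/2}[f=1]\big|\le C\ell^{1/2}|x-1/2|.
\]
\end{lemma}

\begin{proof}
It suffices to prove that
\begin{equation}\label{eq:moment}
\E_x\big[|\Piv|^4;f=1\big]\le C\ell^2\qquad\text{for }x\ge1/2.
\end{equation}
Indeed, Russo's formula reads
$\frac{d}{dx}\P_x[f=1]=x^{-1}\E_x[|\Piv|;f=1]$, and exchanging the colors handles
$f=0$ and $x<1/2$.

\emph{Step 1: two arcs.} Take a Boltzmann triangulation of perimeter $L$ whose
boundary consists of a red arc and a blue arc. Let $N$ count the vertices of the
red arc that are endpoints of an edge crossed by the interface between the arcs.
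We claim that $\|N\|_4\le CL^{1/2}$.

We peel along the interface, as in \cite{Ang}. At each step we reveal the
triangle on the current bichromatic edge and the color of its third vertex, and
keep the component that contains the final edge. This component is again
Boltzmann given its perimeter. Let $(R,B)$ be its numbers of red and blue boundary
vertices. Then $N-1$ is the number of strict descending ladder epochs of $R$.

Put $W_L=9^{-L}Z_L\asymp L^{-5/2}$ and $q_j=9^{-j}Z_{j+1}\asymp j^{-5/2}$. From
\eqref{eq:Z} we have $\sum_{j\ge1}q_j=1/6$ and $\sum_{j\ge1}jq_j=1/3$. Consider
the random walk with steps $(1,0)$, $(0,1)$, $(-j,0)$, $(0,-j)$ of probabilities
$2x/3$, $2(1-x)/3$, $q_j$, $q_j$. A peeling step finds a new vertex with
probability $\frac2{27}Z_{L+1}/Z_L=\frac23W_{L+1}/W_L$. It swallows $j$ vertices
on a given side, when this is possible, with probability
$Z_{j+1}Z_{L-j}/Z_L=q_jW_{L-j}/W_L$. Hence a finite trajectory of $(R,B)$ that
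ends at perimeter $L'$ has $W_{L'}/W_L$ times its probability for the random
walk. This factor is bounded when $L'>L/2$.

Consider the first coordinate of the random walk, started from $0$. Let $G(i)$ be
its expected number of visits to $i\ge0$ before it becomes negative. By time
reversal, $G(i)$ is the expected number of times at which it equals both $i$ and
its running maximum. Its upward steps have size one and its mean $2x/3-1/3$ is
nonnegative, so $G(i)\ge1$. The probability that its first negative value is at
most $-L$ is therefore
\[
\sum_{i\ge0}G(i)\sum_{j\ge L+i}q_j\ge\kappa L^{-1/2}
\]
for an absolute constant $\kappa>0$. A ladder step of this size is impossible for
$R$.

Stop the peeling when it ends or when the perimeter is at most $L/2$. Let $N_1$
count the ladder epochs strictly before this time. The last two paragraphs give
$\P_x[N_1\ge k]\le C(1-\kappa L^{-1/2})^k$. Also $N\le1+N_1+N'$, where $N'$ is the
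analog of $N$ for the remaining polygon. If $u(L)$ is the supremum of $\|N\|_4$
over perimeters at most $L$, with $u(L)=0$ for $L<2$, we obtain
$u(L)\le CL^{1/2}+u(L/2)$. This proves the claim.

\emph{Step 2: four arcs.} Color $\partial_1,\partial_3$ red and
$\partial_2,\partial_4$ blue. Peel along the interface from the edge between
$\partial_1$ and $\partial_2$, until the third vertex lies in
$\partial_3\cup\partial_4$. If it lies in $\partial_4$, then $f=0$. Otherwise,
let $U'$ be the unexplored polygon that contains $\partial_4$. Given its perimeter
$L$, it is a Boltzmann triangulation with unexplored colors. Its boundary consists
of $\partial_4$ and a red arc, which contains a crossing from $\partial_1$ to
$\partial_3$.

Every pivotal vertex lies on this crossing, and its blue arm to $\partial_4$ lies
in $U'$. So it is an endpoint of an edge crossed by the interface of $U'$. By
Step~1, the left side of \eqref{eq:moment} is at most $C\E_x[L^2;f=1]$. Since
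$\E V_L\asymp L^2$ and $U'\subset U$, this is at most
$C'\E V_\ell\le C''\ell^2$.
\end{proof}

\subsection{Four arms and $\eps$-pivotal vertices}

Let $B_\delta(v)$ be the set of vertices of $M^n$ within $d^n$-distance $\delta$
of $v$. We call an inner vertex $v$ \emph{$\delta$-important} if there are four
disjoint monochromatic paths of inner vertices in $B_\delta(v)\setminus\{v\}$,
from neighbors of $v$ to distance at least $\delta/2$, whose colors alternate
around $v$.

\begin{lemma}\label{lem:imp}
Fix $\delta>0$ and let $\sigma$ be a uniform coloring of $M^n$. The probability
that some $\delta$-important vertex is not $\eps$-pivotal tends to $0$ as
$n\to\infty$ and then $\eps\to0$.
\end{lemma}

\begin{proof}
Work in a coupling where (I1) holds and $\Gamma(\sigma)\to\Gamma$ almost surely.
Suppose that, along a subsequence, $v_n$ is $\delta$-important but not
$\eps_n$-pivotal, with $\eps_n\to0$. We derive a contradiction. We may assume that
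$v_n\to z$. By (I1), the arms have Euclidean diameter at least $3\kappa$ for some
$\kappa>0$.

A \emph{petal} is an arc of a loop that meets the cell of $v_n$ exactly at its
two endpoints. The petals cut the complement of this cell in the sphere into
regions, which are the vertices of a tree whose edges are the petals. Each region
has a single color along its boundary, and this boundary is a loop of exactly one
of $\sigma,\sigma^{v_n}$. A petal of diameter less than $\kappa$ cannot separate
two arms, and a single petal cannot separate both red arms from both blue arms.
So two petals have diameter at least $\kappa$. Two edges of a tree have at least
three endpoints. Thus three loops that are changed by the flip each contain a
petal of diameter at least $\kappa$.

One of these loops, say $\lambda_n$, encloses mass less than $\eps_n$. Since
$\mu_\Delta$ has full support, every point inside $\lambda_n$ is within some
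$r_n\to0$ of $\lambda_n$. The large petal of $\lambda_n$ is an arc of a loop
$\eta_n$ of $\sigma$. Along a subsequence, we can parametrize $\eta_n$ so that it
converges uniformly to some $\eta\in\Gamma$, and so that the time interval of the
petal converges. Inside the limiting interval choose $s_1<s_2<s_3$ such that
$z\notin\eta([s_1,s_3])$ and no $\eta(s_i)$ is a double point. This is possible
because the double points have dimension less than one.

Split $\lambda_n$ into $\eta_n([s_1,s_2])$, $\eta_n([s_2,s_3])$ and the remaining
arc. The closed $r_n$-neighborhoods of these three arcs cover the disk bounded by
$\lambda_n$. By the Knaster--Kuratowski--Mazurkiewicz lemma, they have a common
point. Let $y\ne z$ be a subsequential limit of these points. Then $\eta$ visits
$y$ during $[s_1,s_2]$ and during $[s_2,s_3]$. Near $y$, the third arc consists
of pieces of macroscopic loops of $\sigma$. So, by Lemma~\ref{lem:cont}(a), $y$ is
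also visited by another loop of $\Gamma$, or by $\eta$ outside $(s_1,s_3)$. These
three visits cannot all coincide. As there are no triple points, exactly two of
them coincide. Then $y$ is a double point equal to some $\eta(s_i)$, a
contradiction.
\end{proof}

\subsection{Pivotal vertices near the boundary or near each other}

\begin{lemma}\label{lem:close}
Fix $K,K'\ge1$. Let $U$ be a Boltzmann triangulation of perimeter
$\ell\in[K^{-1}n^{1/2},Kn^{1/2}]$, with four fixed arcs of at least $\ell/(2K')$
vertices each, and a uniform coloring. Let $d_U$ be $(3n/4)^{-1/4}$ times its graph
distance. Then
\[
n^{-1/4}\,\E\#\{v\in\Piv:d_U(v,\partial U)\le\delta\}
\quad\text{and}\quad
n^{-1/2}\,\E\#\{(v,w)\in\Piv^2:d_U(v,w)\le\delta\}
\]
tend to $0$ as $n\to\infty$ and then $\delta\to0$, uniformly in $\ell$ and the
arcs.
\end{lemma}

\begin{proof}
After passing to a subsequence and changing $n$ by a bounded factor, we may
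assume that $U=M^n$ and that the relative lengths of the arcs converge. By
Lemma~\ref{lem:moment}, both normalized counts are uniformly integrable. So it
suffices to prove convergence in probability. Use the coupling from the previous
proof. The marked edges converge to four distinct points of $\partial\Delta$ that
are independent of $\Gamma$, and hence lie on no loop.

Suppose that pivotal vertices $v_n$ converge, along a subsequence, to a point $z$
of the closed limiting arc $\partial_2$. If $z$ is an endpoint of this arc, one of
the red arms of $v_n$ is macroscopic. The outer loop of its cluster then converges
along a subsequence to a loop through $z$, which is impossible. Otherwise, the
arms to $\partial_1,\partial_4,\partial_3$ are macroscopic. Recall that all
boundary vertices are blue in the definition of $\Gamma(\sigma)$. Together with
the boundary on both sides of $z$, the arms give five crossings of alternating
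colors of a half-annulus around $z$, with inner radius $o(1)$ and fixed outer
radius. So four disjoint arcs of loops cross this half-annulus. By
Lemma~\ref{lem:cont}(a), $z$ is a double point on $\partial\Delta$, which is again
impossible.

The same argument applies to $\partial_4$, and by color symmetry to $\partial_1$
and $\partial_3$. Thus, for small $\delta_0$, with probability close to one no
pivotal vertex is within distance $\delta_0$ of $\partial U$. This proves the first
claim.

On this event every pivotal vertex is $\delta_0$-important. By
Lemma~\ref{lem:imp}, for small $\eps$ they are all $\eps$-pivotal with probability
close to one. By (I3), $n^{-1/2}$ times the number of pairs of $\eps$-pivotal
vertices within distance $\delta$ tends to $0$ in probability as $n\to\infty$ and
then $\delta\to0$. This proves the second claim.
\end{proof}

\section{Stability of the cutoff}\label{sec:stab}

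\subsection{An inequality on the hypercube}

In this subsection $V$ is any finite set, $\{0,1\}^V$ carries the uniform
measure, and $f$ is any Boolean function on it. Let $(\sigma_t)$ be the stationary
process in which each coordinate flips at rate $r$. For $v\in V$, let $G_v$ be an
event that does not depend on the coordinate $v$. Let $(\tilde\sigma_t)$ have the
same initial state and clocks, but ignore a ring at $v$ when its state is not in
$G_v$. Its rates are symmetric, so it also preserves the uniform measure.

\begin{lemma}\label{lem:cube}
For each $v$, let $A_v$ be an event determined by the coordinates in a set
$B_v\subset V\setminus\{v\}$. Put $N=r|\Piv|$ and
\begin{gather*}
\alpha=r\sum_v\P[v\in\Piv,\ A_v^c],\qquad
\beta=r^2\sum_v\sum_{w\in B_v}\P[v,w\in\Piv],\\
\gamma=\P\Big[\bigcup_v(A_v\setminus G_v)\Big],\qquad
\chi=\alpha+2T\beta+(\gamma\,\E N^2)^{1/2}.
\end{gather*}
Then
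$\P[f(\sigma_t)\ne f(\tilde\sigma_t)\text{ for some }t\le T]
\le T\chi+2T^2(\chi\,\E N^3)^{1/2}$.
\end{lemma}

\begin{proof}
If $f(\sigma^w)=f(\sigma)$ and $f(\sigma^{vw})=f(\sigma^v)$, then $v$ is pivotal
for $\sigma^w$ exactly when it is pivotal for $\sigma$. Therefore
\begin{equation}\label{eq:pair}
v\in\Piv(\sigma)\setminus\Piv(\sigma^w)\quad\Longrightarrow\quad
\{v,w\}\subset\Piv(\sigma)\ \text{ or }\ \{v,w\}\subset\Piv(\sigma^v).
\end{equation}

\emph{Step 1: two times.} Let
$X_t=r\#\{v\in\Piv(\sigma_0):\sigma_t\notin G_v\}$. We claim that $\E X_t\le\chi$
for $t\le T$. Fix $v$, and let $\hat\sigma_s$ agree with $\sigma_s$ on $B_v$ and
with $\sigma_0$ elsewhere. This process is stationary, and $\sigma_t\in A_v$ if
and only if $\hat\sigma_t\in A_v$. Suppose that $v\in\Piv(\sigma_0)$ and
$\sigma_t\notin A_v$. Then either $v\in\Piv(\hat\sigma_t)$ and
$\hat\sigma_t\notin A_v$, or a flip in $B_v$ ends the pivotality of $v$ for
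$\hat\sigma$ before time $t$. By \eqref{eq:pair}, the expected number of such
flips is at most $2tr\sum_{w\in B_v}\P[v,w\in\Piv]$. Summing over $v$ gives
\[
r\,\E\#\{v\in\Piv(\sigma_0):\sigma_t\notin A_v\}\le\alpha+2T\beta.
\]
The other vertices counted by $X_t$ satisfy $\sigma_t\in A_v\setminus G_v$. By
Cauchy--Schwarz, they contribute at most $(\gamma\,\E N^2)^{1/2}$.

\emph{Step 2: a time interval.} Let
\[
\Lambda=r\sum_v\P[\sigma_0\notin G_v,\ v\in\Piv(\sigma_t)\text{ for some }t\le T].
\]
A vertex that is pivotal at some time either is pivotal at time $T$, or stops
being pivotal by then. By \eqref{eq:pair}, the latter happens at rate at most
$(N(\sigma_t)+N(\sigma_t^v))\1_{v\in\Piv(\sigma_t)}$. Flipping the coordinate $v$
along the whole trajectory preserves its law and the events $\sigma_0\notin G_v$
and $v\in\Piv(\sigma_t)$. So the two terms of this rate contribute equally. By
reversibility,
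\[
\Lambda\le\E X_T+2\int_0^T\E[N(\sigma_0)X_t]\,dt\le\chi+2T(\chi\,\E N^3)^{1/2}.
\]
The last step uses $N(\sigma_0)X_t\le N(\sigma_0)^{3/2}X_t^{1/2}$ and
Cauchy--Schwarz.

\emph{Step 3: interpolation.} Let $\sigma^{[s]}$ follow $\tilde\sigma$ on $[0,s]$
and accept every later ring. Then $\sigma^{[0]}=\sigma$ and
$\sigma^{[T]}=\tilde\sigma$ on $[0,T]$. As $s$ increases, the trajectory
$\sigma^{[s]}$ changes only when $s$ passes a ring that $\tilde\sigma$ ignores. If
this ring is at $v$, the change flips the coordinate $v$ at all times $t\ge s$ and
does nothing else. So if $f(\sigma_t)\ne f(\tilde\sigma_t)$ for some $t\le T$,
there is a ring $(v,s)$ with $\tilde\sigma_{s-}\notin G_v$ and
$v\in\Piv(\sigma_t^{[s]})$ for some $t\in[s,T]$. For fixed $s$, the state
$\tilde\sigma_{s-}$ is uniform and independent of the later rings. By the Mecke
formula, the expected number of such rings is at most $T\Lambda$.
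\end{proof}

\subsection{Crossings of Boltzmann pockets}

Let $\sigma'$ be a uniform coloring of $M^n$. Each simple cycle of red inner
vertices bounds a closed disk. A \emph{pocket} is such a disk that is maximal for
inclusion and has perimeter at least $3$. We root each pocket by a rule that
depends only on the colored map outside the interiors of the pockets.

\begin{lemma}\label{lem:pocket}
Given their perimeters $\ell_i$, the pockets are independent Boltzmann
triangulations. Moreover, $\E\sum_i\ell_i^2\le Cn$.
\end{lemma}

\begin{proof}
Suppose that the disks of two red cycles have overlapping interiors and are not
nested. Then the cycles share at least two vertices. Their union is $2$-connected,
so its outer boundary is a red cycle enclosing both. Hence pockets have disjoint
interiors.

Replace the contents of the pockets by arbitrary colored triangulations with the
same perimeters. By the operation above, every red cycle of the new map is enclosed
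by one that uses no edge interior to a pocket, and the latter is a red cycle of
the old map. So the maximal cycles are unchanged. The weight of a colored map is a
product over its inner vertices, and the first claim follows. The second follows
from $\E V_\ell\asymp\ell^2$, since $M^n$ has $O(n)$ vertices on average.
\end{proof}

Let $\sigma'_1,\dots,\sigma'_m$ be uniform colorings of $M^n$, conditionally
independent of each other and of the dynamics. Consider each pocket of each
$\sigma'_j$ with perimeter in $[K^{-1}n^{1/2},Kn^{1/2}]$. On its boundary place
$K'$ \emph{grid edges}, equally spaced up to rounding and starting from the root.
Let $\cF=\cF_n(m,K,K')$ be the family of all crossing functions of these pockets
whose marked edges are grid edges. By Lemma~\ref{lem:pocket}, $\E|\cF|$ is bounded
in $n$.

\begin{lemma}\label{lem:sep}
For each $\zeta>0$ there are $m,K,K'$ such that the following holds with
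probability at least $1-\zeta$ for all large $n$. Any two colorings $\tau,\tau'$ of
$M^n$ with $f(\tau)=f(\tau')$ for all $f\in\cF$ satisfy
$d_\cH(S(\tau),S(\tau'))<\zeta$.
\end{lemma}

\begin{proof}
\emph{Step 1: finitely many shapes.} For an embedding $H:[-4,4]^2\to\Delta$, let
$Q^+_H=H([-4,4]\times[-1,1])$ and $Q^-_H=H([-1,1]\times[-4,4])$, both crossed from
left to right. Suppose that $S\ne S'$ in $\cH$, say $Q\in S\setminus S'$. Since
$S'$ is closed, we can extend and reparametrize $Q$ to get an $H$ with $Q_H^+<Q$
and $Q_H^-\notin S'$. The conditions $Q_H^+\in S$ and $Q_H^-\notin S'$ then hold on
a neighborhood of $(S,S')$. By compactness, finitely many $H$ suffice for all pairs
at distance at least $\zeta$. It is therefore enough to fix $H$ and find, with
probability arbitrarily close to one, some $f\in\cF$ such that for every coloring
$\tau$,
\begin{equation}\label{eq:sandwich}
Q_H^+\in S(\tau)\ \Longrightarrow\ f(\tau)=1\ \Longrightarrow\ Q_H^-\in S(\tau).
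\end{equation}
We choose $m$, then $K$, then $K'$ large. From now on we use the coordinates
$(x,y)$ given by $H$. Put $I=[-2,2]^2$ and $O=(-3,3)^2$.

\emph{Step 2: a pocket between $I$ and $O$.} With positive probability, a $\CLE_6$
has a loop in $O\setminus I$ that winds around $0$, and all its loops that wind
around $0$ lie in $O$. To see this, take two disjoint concentric closed annuli in
$O\setminus I$. On the triangular lattice, ask for a red circuit in the inner one,
and for a blue circuit in the outer one that is joined to $\partial\Delta$ in blue.
By the RSW and FKG inequalities this has probability bounded below, and we pass to
the limit.

By (I2), if $m$ is large, then with probability close to one some $\sigma'_j$ has
the same property, with the loop in a fixed compact subset of $O\setminus I$. The
red vertices along this loop contain a simple cycle surrounding $I$. Let $U$ be the
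pocket that contains this cycle. The outer loop of the red cluster of $\partial U$
winds around $0$, so it lies in $O$. Hence $\partial U\subset O\setminus I$.

\emph{Step 3: the perimeter and the grid.} Since $U\supset I$, for small
$\kappa>0$ it has at least $\kappa n$ inner vertices with probability close to one.
By Lemma~\ref{lem:pocket}, the expected number of pockets with perimeter above
$Kn^{1/2}$ is at most $Cm/K^2$. The expected number with perimeter below
$K^{-1}n^{1/2}$ and at least $\kappa n$ inner vertices is at most
\[
\frac{Cm}{\kappa}\,\sup_\ell\E\big[V_\ell/\ell^2;\ V_\ell/\ell^2\ge\kappa K^2\big].
\]
Both bounds are small for large $K$, so we may assume that $U$ is one of the pockets
used in $\cF$. The expected number of those pockets is bounded. By the estimate on
boundary arcs in Section~\ref{sec:pre} and by (I1), we can choose $K'$ such that,
with probability close to one, all arcs of $\partial U$ between consecutive grid
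edges have diameter less than $1/4$.

\emph{Step 4: the crossing function.} Follow the four half-diagonals from $0$ until
they first hit $\partial U$. They cut $U$ into four sectors, and $\partial U$ into a
left, a bottom, a right and a top arc. Move each hitting point along $\partial U$ to
the next grid edge, and let $f\in\cF$ be the resulting left-right crossing function.
This move does not change the four arcs within the bands $|y|\le3/2$ and
$|x|\le3/2$.

Suppose that $Q_H^+\in S(\tau)$. Since the faces are small, there is a path of red
vertices in the band $|y|\le3/2$ from $\{x<-3\}$ to $\{x>3\}$. Outside $I$ it
avoids the diagonals. Consider its excursions into the interior of $U$ that meet
$I$. Each one starts on the left or right arc, according to the side through which
it first enters $I$. It ends on the arc given by the side of its last exit from $I$.
Between two consecutive such excursions the path avoids $I$, so the sign of $x$ does
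not change. The first excursion starts on the left and the last one ends on the
right. Hence one of them runs from the left arc to the right arc, and $f(\tau)=1$.

If $Q_H^-\notin S(\tau)$, then a blue path crosses $[-1,1]\times[-4,4]$ vertically.
The same argument gives a blue crossing of $U$ from the bottom arc to the top arc,
so $f(\tau)=0$. This proves \eqref{eq:sandwich}.
\end{proof}

\subsection{Proofs of Proposition~\ref{prop:stab} and Theorem~\ref{thm:window}}

\begin{proof}[Proof of Proposition~\ref{prop:stab}]
By Lemma~\ref{lem:sep}, it suffices to fix $m,K,K'$ and show that
\begin{equation}\label{eq:goal}
\lim_{\eps\to0}\limsup_{n\to\infty}
\P\big[f(\sigma_t)\ne f(\sigma^\eps_t)\text{ for some }f\in\cF,\ t\le T\big]=0.
\end{equation}
Condition on $\mathcal E=(M^n,\sigma_1',\dots,\sigma_m')$ and fix $\delta>0$. For
$f\in\cF$ with pocket $U$, apply Lemma~\ref{lem:cube} with $r=n^{-1/4}$ and
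$G_v=\{v\text{ is $\eps$-pivotal}\}$. If $v\in U$ and $d_U(v,\partial U)>\delta$,
take $B_v=B_\delta(v)\setminus\{v\}$ and $A_v=\{v\text{ is $\delta$-important}\}$.
For such $v$, the balls of radius $\delta$ in $U$ and in $M^n$ coincide, and
$v\in\Piv$ implies $A_v$. For all other $v$, take $A_v$ and $B_v$ empty.

Write $N_f,\alpha_f,\beta_f,\gamma_f$ for the resulting quantities. By
Lemmas~\ref{lem:pocket} and~\ref{lem:moment}, the variables $|\cF|$ and
$\sum_f\E[N_f^4\mid\mathcal E]$ have bounded means, and they do not depend on
$\delta$ or $\eps$. By Lemmas~\ref{lem:pocket} and~\ref{lem:close},
$\E\sum_f(\alpha_f+\beta_f)\to0$ as $n\to\infty$ and then $\delta\to0$. By
Lemma~\ref{lem:imp}, for fixed $\delta$ we have $\max_f\gamma_f\to0$ in probability
as $n\to\infty$ and then $\eps\to0$.

Sum the bounds of Lemma~\ref{lem:cube} over $\cF$, and choose first $\delta$ and
then $\eps$ small. We see that the conditional probability given $\mathcal E$ of the
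event in \eqref{eq:goal} tends to $0$ in probability as $n\to\infty$ and then
$\eps\to0$. Since it is at most $1$, \eqref{eq:goal} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:window}]
Couple $\tau_n$ monotonically with a uniform coloring $\sigma$, independently of the
$\sigma_j'$ given $M^n$. Crossing functions are increasing. By
Lemmas~\ref{lem:moment} and~\ref{lem:pocket}, the expected number of $f\in\cF$ with
$f(\tau_n)\ne f(\sigma)$ is $O(|\lambda_n|)$. If $\lambda_n\to0$,
Lemma~\ref{lem:sep} gives $d_\cH(S(\tau_n),S(\sigma))\to0$ in probability. The
convergence, including its quenched form, then follows from Theorem~\ref{thm:dyn}.

Suppose that $\lambda_n\ge\lambda>0$ along a subsequence, and let $S$ be a limit in
law of $S(\tau_n)$ along it. In dynamical percolation, each vertex is independently
red at some time in $[0,2\lambda]$ with probability at most $1/2+\lambda n^{-1/4}$.
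So we can couple with $S(\tau_n)\supset S(\sigma_t)$ for all $t\le2\lambda$.
Inclusion is a closed relation on $\cH$. By Theorem~\ref{thm:dyn}, for every quad $Q$
and every finite $J\subset[0,2\lambda]$,
\[
\P[Q\in S]\ge\P[Q\in\omega_t\text{ for some }t\in J].
\]
By RSW, $0<\P[Q\in\omega_0]<1$. For $J=\{0,2\lambda\}$, the right side is strictly
larger than $\P[Q\in\omega_0]$. Otherwise, by stationarity, $\1_{Q\in\omega_t}$ would
be constant along the multiples of $2\lambda$, contradicting mixing. So $S$ does not
have the law of $\omega_0$. If $\lambda_n\to\infty$, we may take $J=\{1,\dots,k\}$
for any $k$, and mixing gives $\P[Q\in S]=1$. For negative $\lambda_n$, use the
vertices that stay red throughout $[0,2\lambda]$ and reverse the inclusions.
\end{proof}

\appendix
\section{Proofs of Lemmas~\ref{lem:draw} and~\ref{lem:cont}}

The first proof is in the spirit of Youngs' approximation of monotone maps
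\cite{You}. The second adapts the way crossings are read from loops in \cite{CN} and
\cite[Section~2.3]{GPS13}.

\begin{proof}[Proof of Lemma~\ref{lem:draw}]
Extend $\Cdy^n$ affinely over the faces to a map $\psi_n$, and work in the coupling
of (I1). The images of the faces shrink uniformly and the image of $\psi_n$ becomes
dense. Points with nearby images are joined by a $d^n$-geodesic with small image. By
concatenating such geodesics, we can \emph{lift} any path in $\ol\Delta$: there are
paths in $|M^n|$ whose images converge to it uniformly, up to reparametrization. Their
endpoints may be any points whose images have the correct limits. If the path is
simple, chronological loop erasure gives simple lifts.

Identify $\ol\Delta$ with a square and fix a $k\times k$ grid, $k\ge3$. By (I1), we
can define $\varphi_n$ on $\partial M^n$ as a homeomorphism within $o(1)$ of
$\psi_n$. Lift the interior horizontal grid lines, and trim the lifts to crosscuts.
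For large $n$ they are disjoint and cut $|M^n|$ into $k$ strips. Map each crosscut
homeomorphically, and within $o(1)$ of $\psi_n$, onto the segment between the images
of its endpoints. Next lift the interior vertical lines. From each lift, take one
subarc crossing each strip, and map it onto a segment in the same way. This cuts
$|M^n|$ into $k^2$ Jordan domains, and $\varphi_n$ extends over them by the
Schoenflies theorem.

The boundary of each domain is mapped by $\psi_n$ within $o(1)$ of the corresponding
closed grid square. So is the whole domain. Otherwise, a point of the domain has its
image converging, along a subsequence, to a point outside that square. Join this point
to the outer boundary by a path that avoids the square. Its lift leaves the domain
without meeting the boundary of the domain, which is absurd.

Thus $\limsup_n\|\varphi_n-\psi_n\|_\infty=O(1/k)$. Homeomorphisms of disks can be
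uniformly approximated by piecewise linear ones. So the infimum of
$\|\varphi-\psi_n\|_\infty$ over piecewise linear homeomorphisms $\varphi$ tends to
$0$ in probability. For each marked map, choose a $\varphi$ within $1/n$ of this
infimum.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cont}]
(a) Suppose that two distinct loops of $\tau_n$ converge to $\eta\in\Gamma$. They have
the same nonzero winding number around some point. So they are nested with the same
orientation, and a loop of the opposite orientation separates them. Along a
subsequence this loop converges to some $\eta'\in\Gamma$. Off $\eta\cup\eta'$, the
winding numbers satisfy $w_{\eta'}=-w_\eta$, so $\eta'\ne\eta$. The functions $w_\eta$
and $-w_{\eta'}$ glue to a function on the complement of $\eta\cap\eta'$ that is
locally constant but not constant. So $\eta\cap\eta'$ disconnects the plane. This is
impossible for a set of dimension less than one.

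(b) Take a countable dense family of piecewise linear embeddings
$H:[-2,2]^2\to\Delta$, and consider the quads $Q=H([-s,s]^2)$. For almost every
$\Gamma$, every $H$ and almost every $s\in(0,2)$, the following hold.
\begin{itemize}
\item No corner of $Q$ lies on a loop, and arbitrarily small loops wind around each
corner. This follows from Fubini's theorem.
\item No double point lies on $\partial Q$, since the double points have dimension less
than one and $\|H^{-1}(\cdot)\|_\infty$ is Lipschitz.
\item A loop that hits $\partial Q$ at some time leaves the closed quad at arbitrarily
close times. Indeed, a continuous function has only countably many local maximum values.
\end{itemize}
We may also require that the loops of every $\tau_n$ cross $\partial Q$ transversally
and avoid the corners. The quads with these properties are dense. Fix one of them.

A \emph{chord} is an excursion of a loop into the interior of $Q$. By the third
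property, chords of $\tau_n$ with diameter bounded below converge along subsequences to
chords of $\Gamma$, and every chord of $\Gamma$ is a limit of chords of $\tau_n$. If
$\Gamma$ has a chord between the left and right sides, then $Q\in S(\tau_n)$ for large
$n$. If it has one between the top and bottom sides, then $Q\notin S(\tau_n)$ for large
$n$.

Otherwise, $\tau_n$ has neither kind of chord for large $n$. Among the chords between the
left and bottom sides, take the one whose left endpoint is highest. For $\Gamma$ it exists
and is unique by the three properties, so the corresponding chords of $\tau_n$ converge to
it. Consider the monochromatic region of $\tau_n$ in $Q$ that borders this chord on the
side away from the bottom left corner. No chord separates this region from any side of $Q$,
so it touches all four sides. Its color decides whether $Q\in S(\tau_n)$, and this color is
determined by the orientation of the chord.

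In all cases, $\1_{Q\in S(\tau_n)}$ is eventually constant. Let $S,S'$ be subsequential
limits of $S(\tau_n)$ and let $Q_0\in S$. Each $Q<Q_0$ in our dense family belongs to
$S(\tau_n)$ infinitely often, hence eventually, and so belongs to $S'$. As $S'$ is closed,
$Q_0\in S'$. By symmetry $S=S'$, so $S(\tau_n)$ converges. Interleaving two sequences shows
that the limit depends only on $\Gamma$. Taking an almost surely convergent sequence of
percolations on the triangular lattice identifies the limit as $\omega(\Gamma)$.
\end{proof}

\end{document}
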